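\documentclass[11pt,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\K}{\mathbf K}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\U}{\mathcal U}
\newcommand{\dd}{\mathfrak d}
\newcommand{\PSL}{\mathrm{PSL}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Resonances in the critical strip]{Superlinearly many resonances in the critical strip for almost every Schottky surface and its covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost every convex co-compact hyperbolic surface of infinite area and Euler characteristic at most $-2$ has, for every $\epsilon>0$ and all sufficiently large $T$, at least
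$T\cdot2^{(1-\epsilon)\log T/\log\log T}$
resonances with $\Re s>0$ and $|\Im s|\leq T$. Each degree $n$ cover of such a surface has $n-1$ times as many new resonances there. The general lower bound in the literature is sublinear, holds along a sequence of heights, and needs a wider strip. The proof deforms the surface in a complex direction, which damps all closed geodesics outside a two-letter subshift in a long thin pair of pants. The transfer operator of this subshift is almost a multiple of a large unitary matrix, and subharmonicity carries its zeros back to real surfaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study how many resonances a Schottky surface must have. The difficulty is easiest to see by comparison with graphs. The resonances of a finite $k$-regular graph, $k\geq3$, are the eigenvalues of its non-backtracking matrix. This matrix is not normal, but its determinant is a non-zero integer, so a fixed proportion of its eigenvalues stay away from $0$. For a hyperbolic surface of infinite area the matrix is replaced by a compact transfer operator, and there is no such identity. Information on its singular values does not prevent this operator from being almost nilpotent.

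Let $X=\Gamma\backslash\mathbb H$ be a connected, oriented, non-elementary, non-compact, convex co-compact hyperbolic surface. Write $\delta\in(0,1)$ for the dimension of its limit set. The \emph{resonances} of $X$ are the poles of the meromorphic continuation of $(\Delta_X-s(1-s))^{-1}$, and we always count them with multiplicity. They lie in $\Re s\leq\delta$. By \cite{Zw,GLZ}, for each $\sigma\in\R$ there are $O(T^{1+\delta})$ of them with $\Re s\geq\sigma$ and $|\Im s|\leq T$. The \emph{fractal Weyl conjecture} \cite{LSZ,GLZ} predicts that this is sharp once $\sigma$ is small enough. In the other direction, Guillop\'e and Zworski \cite{GZ} proved that for each $\epsilon>0$ there is a $\sigma$ for which the count is not $O(T^{1-\epsilon})$.

We count only in the critical strip $0<\Re s\leq\delta$. Put
\[
\mathcal N_X(T)=\#\{\text{resonances } s:\ \Re s>0,\ |\Im s|\leq T\},\qquad
F_\epsilon(T)=T\cdot2^{(1-\epsilon)\log T/\log\log T}.
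\]
Fix a compact connected oriented surface $\Sigma$ with non-empty boundary and $\chi(\Sigma)\leq-2$. Let $\mathcal T(\Sigma)\cong\R^{-3\chi(\Sigma)}$ be the Teichm\"uller space of complete hyperbolic metrics on its interior with funnel ends. We give it Lebesgue measure in Fenchel--Nielsen coordinates.

\begin{thm}\label{thm:main}
For almost every $X\in\mathcal T(\Sigma)$, every $\epsilon>0$ and all $T\geq T_0(X,\epsilon)$,
\[
\mathcal N_X(T)\geq F_\epsilon(T).
\]
\end{thm}

\begin{rem}
In particular $\mathcal N_X(T)/T$ tends to infinity faster than $\exp((\log T)^a)$ for every $a<1$. This falls short of the fractal Weyl conjecture: $F_\epsilon(T)=T^{1+o(1)}$, and we do not gain a fixed power of $T$. The method also leaves out pairs of pants and one-holed tori.
\end{rem}

\begin{rem}
Jakobson and Naud \cite{JN} conjectured that the infimum $G(X)$ of those $\sigma$ for which $\{\Re s\geq\sigma\}$ contains finitely many resonances is $\delta/2$. They proved $G(X)>0$ when $\delta<\frac12$, and for subgroups of arithmetic groups when $\delta>\frac12$. Theorem \ref{thm:main} produces infinitely many resonances in $\Re s>0$ with no condition on $\delta$ and no arithmetic input.
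\end{rem}

We turn to covers. If $X_n\to X$ is a cover of degree $n$, then the resonances of $X$ are among those of $X_n$, and the remaining ones are called \emph{new}. Magee and Naud \cite{MN} showed that a random cover has no new resonances in a given compact subset of $\Re s>3\delta/4$, with probability tending to $1$. The threshold was later lowered to $\delta/2$ \cite{MN2,CMN}. In contrast, the critical strip as a whole contains many.

\begin{thm}\label{thm:covers}
For almost every $X\in\mathcal T(\Sigma)$, every finite cover $X_n\to X$ of degree $n$, every $\epsilon>0$ and all $T\geq T_0(X_n,\epsilon)$, the surface $X_n$ has at least $(n-1)F_\epsilon(T)$ new resonances with $\Re s>0$ and $|\Im s|\leq T$.
\end{thm}

Both theorems come from an estimate that is uniform over unitary twists. For a finite dimensional unitary representation $(\rho,V)$ of $\pi_1(\Sigma)$, let $\mathcal N_{X,\rho}(T)$ be the number of zeros of the twisted Selberg zeta function $Z_{X,\rho}$ with $\Re s>0$ and $1\leq\Im s\leq T$.

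\begin{thm}\label{thm:twisted}
Let $\mathcal K\subset\mathcal T(\Sigma)$ be compact and let $\epsilon>0$. There is $T_0(\mathcal K,\epsilon)$ such that for all $T\geq T_0$ and all $(\rho,V)$, the set
\[
\{X\in\mathcal K:\ \mathcal N_{X,\rho}(T)<(\dim V)F_\epsilon(T)\}
\]
has measure at most $(\log T)^{-2}$.
\end{thm}

\begin{rem}
Suppose that $X$ is sampled from a bounded density on $\mathcal K$, and that $X_n$ is an independent random cover in the permutation model of \cite{MN}. Summing Theorem \ref{thm:twisted} over dyadic heights shows that the bound of Theorem \ref{thm:covers} holds for all $T\geq T_1$ with probability $1-O(1/\log T_1)$, uniformly in $n$.
\end{rem}

\subsection{Prior work}

\textbf{Upper bounds.} Fractal upper bounds for resonances originate with Sj\"ostrand \cite{Sj}. For surfaces they were proved in \cite{Zw,GLZ}, and their dependence on covers was studied by Pohl and Soares \cite{PS}. To the right of $\delta/2$ they were improved by Naud \cite{Na} and Dyatlov \cite{Dy}, and recently by Cunningham \cite{Cu} and Soares \cite{So}.

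\textbf{Lower bounds.} The closest earlier results are those of \cite{GZ,JN} quoted above. They rest on trace formulas at times of order $\log T$. Nonnenmacher and Zworski \cite{NZ} verified the fractal Weyl law for Walsh quantized open baker's maps, which are built from a shift of digits and a small Fourier matrix. The unitary matrix in \S\ref{sec:transfer} resembles that model.

\textbf{Complex parameters.} Herman \cite{He} obtained lower bounds for Lyapunov exponents from subharmonicity in a complex parameter. Christiansen \cite{Ch} brought plurisubharmonic functions into resonance counting, and they were applied to manifolds that are hyperbolic near infinity in \cite{BCHP}. These works count resonances in large discs. Here the count is in a strip, and the deformation has size $T^{-1+o(1)}$ and a direction that depends on $T$. Part of it is a strip deformation in the sense of Thurston; see \cite{DGK}.

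\subsection{Overview of proofs and paper organization}

After the preliminaries in \S\ref{sec:prelim}, we use a high power of a Dehn twist in \S\ref{sec:pants} to find a basis $A,B,G_3,\ldots,G_r$ of $\Gamma$ in which $A$ and $B$ have bounded translation lengths and axes at distance about $\Lambda=(1+\epsilon)\log\log T$. Consider the words $A^{\pm1}B^{\pm1}A^{\pm1}\cdots$. Changing one sign changes the length of such a word by only $O(e^{-\Lambda})$. Hence the $2^{m+1}$ intervals coded by those with $m\approx\log T/\Lambda$ letters all have comparable size, which is about $1/T$.

In \S\ref{sec:deriv} we construct a real deformation that lengthens all other geodesics and almost preserves the lengths of these. Following it in an imaginary direction damps the other geodesics. In \S\ref{sec:transfer} we show that the damped transfer operator is close to a multiple of a unitary matrix of size $2^{m+1}\dim V$, so that the zeta function has many zeros. In \S\ref{sec:average} we return to real surfaces by means of a bounded subharmonic function, which is essentially the mean real part of the rightmost zeros. This succeeds for a proportion $c/\log\log T$ of the surfaces in every small cube. Repeating the argument at many scales in \S\ref{sec:proofs} gives the theorems.

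\subsection{Notation}

We write $s=\sigma+it$. The letters $c,C$ denote positive constants that may change from line to line. All constants, including those implicit in $O(\cdot)$, $o(\cdot)$ and $\asymp$, depend only on $\epsilon$ and on the data fixed in \S\ref{subsec:families} and Lemma \ref{lem:topology}. They never depend on $\rho$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Schottky groups in holomorphic families}\label{subsec:families}

From now on $\Gamma=\pi_1(\Sigma)$, which is free of rank $r=1-\chi(\Sigma)\geq3$. Fix a point of $\mathcal T(\Sigma)$ and realize it by a Schottky group \cite[Ch.~15]{Bo}. Choose a holomorphic chart $z\mapsto j_z$ of $\mathrm{Hom}(\Gamma,\PSL_2(\C))\cong\PSL_2(\C)^r$ centered at this realization. Here $z$ ranges over a small ball $\mathbf B\subset\C^d$, $d=3r$, and real $z$ correspond to real representations. For real $z$ we get a surface $X_z$, and $z\mapsto X_z$ is a submersion to $\mathcal T(\Sigma)$. We fix a closed real cube $\K$ centered at $0$ in the interior of $\mathbf B$.

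Let $\|\gamma\|$ be the cyclically reduced length of $\gamma$ in a fixed basis. If $\mathbf B$ is small, the generators $j_z(\cdot)$ still map the Schottky discs strictly inside one another. Thus for $\gamma\neq1$ the multiplier of $j_z(\gamma)$ at its attracting fixed point is $e^{-\ell_\gamma(z)}$, where $\ell_\gamma$ is holomorphic, equals the geodesic length for real $z$, and satisfies
\begin{equation}\label{eq:length}
c\|\gamma\|\leq\Re\ell_\gamma(z)\leq|\ell_\gamma(z)|\leq C\|\gamma\|.
\end{equation}
By Cauchy's estimates, the first and second derivatives of $\ell_\gamma$ are $O(\|\gamma\|)$ near $\K$.

\subsection{Functional spaces and transfer operators}\label{subsec:operators}

For a disc $D$ with center $x_0$ and radius $R$, let $H^2(D)$ be the Hardy space with orthonormal basis $((x-x_0)/R)^\nu$, $\nu\geq0$. Consider a directed graph with finitely many vertices and countably many edges, with a disc $D_{\mathbf c}$ at each vertex $\mathbf c$. Suppose that each edge $e$ from $\mathbf c$ to $\mathbf c'$ carries
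\begin{itemize}
\item an element $\gamma_e\in\Gamma$,
\item a M\"obius map $\varphi_e$ sending $D_{\mathbf c}$ into a fixed compact subset of $D_{\mathbf c'}$,
\item a holomorphic function $\tau_e$ on $D_{\mathbf c}$ with $e^{-\tau_e}=\pm\varphi_e'$.
\end{itemize}
On $\bigoplus_{\mathbf c}H^2(D_{\mathbf c})\otimes V$ define
\[
\LL_sf(x)=\sum_{e\text{ from }\mathbf c}e^{-s\tau_e(x)}\rho(\gamma_e)^{-1}f(\varphi_e(x)),\qquad x\in D_{\mathbf c}.
\]
This is trace class when $\sum_e\sup|e^{-s\tau_e}|<\infty$. For a closed path $p=(e_1,\ldots,e_l)$ let $\gamma_p=\gamma_{e_l}\cdots\gamma_{e_1}$, and let $\ell_p$ be the sum of the $\tau_{e_i}$ along the associated periodic orbit. In our applications that orbit has multiplier $e^{-\ell_p}$. If $\sum_p|e^{-s\ell_p}|<\infty$, where $p$ runs over primitive closed paths up to rotation, then
\begin{equation}\label{eq:euler}
\det(1-\LL_s)=\prod_p\prod_{\nu\geq0}\det\bigl(1-\rho(\gamma_p)^{-1}e^{-(s+\nu)\ell_p}\bigr).
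\end{equation}
Indeed, the holomorphic fixed point formula \cite[Lemma 15.9]{Bo} gives the corresponding product for $\det(1-u\LL_s)$ when $u$ is small, and both sides extend holomorphically to $|u|<1$ and continuously to $u=1$.

\subsection{Selberg zeta functions}\label{subsec:zeta}

Apply this to the fixed Schottky discs and the generators $j_z(\cdot)$. The determinant is a holomorphic function $Z(s,z)$ on $\C\times\mathbf B$, and
\begin{equation}\label{eq:selberg}
Z(s,z)=\prod_\gamma\prod_{\nu\geq0}\det\bigl(1-\rho(\gamma)^{-1}e^{-(s+\nu)\ell_\gamma(z)}\bigr)
\end{equation}
whenever $\sum_\gamma|e^{-s\ell_\gamma(z)}|<\infty$. Here $\gamma$ runs over the non-trivial conjugacy classes that are not proper powers. For real $z$ we have $Z(s,z)=Z_{X_z,\rho}(s)$.

We use two known facts. First, the non-real zeros of the untwisted function $Z_X$ in $\Re s>0$ are exactly the resonances there, with multiplicity \cite{PP}. Second, if $X_n\to X$ has degree $n$, then $Z_{X_n}=Z_XZ_{X,\rho_n^0}$, where $\rho_n^0$ is the complement of the constants in the permutation representation on the sheets \cite[Prop.~4.4]{MN}. Note that $\dim\rho_n^0=n-1$.

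\section{Words and encodings adapted to a thin pair of pants}\label{sec:pants}

\subsection{A twisted basis}

\begin{lem}\label{lem:topology}
There are disjoint arcs cutting $\Sigma$ into a disc, with dual basis $A_0,B_0,\ldots$ of $\Gamma$, and a Dehn twist inducing an automorphism $\Phi$, such that
\[
\Phi^k(A_0)=A_0,\qquad\Phi^k(B_0)=W^kB_0W^{-k}\qquad(k\geq0)
\]
for some $W\in\Gamma$ that commutes with neither $A_0$ nor $B_0$.
\end{lem}

\begin{proof}
Build $\Sigma$ from a disc by attaching $r$ bands, and take as arcs their co-cores. Let the first two bands form a pair of pants $P$ with boundary loops $A_0$, $B_0$ and $A_0B_0$. Attach the third band with at least one foot on the last of these. This gives a four-holed sphere or a two-holed torus, as we please, and every allowed type of $\Sigma$ is reached from one of these by adding bands.

The three boundary curves of $P$ are pairwise non-homotopic, and $A_0B_0$ is not peripheral in $\Sigma$. In a pants decomposition containing $P$, the curve $A_0B_0$ therefore separates $P$ from a different pair of pants. The two form a four-holed sphere. It contains a simple closed curve $W$ that meets $P$ in one arc, which separates the first two bands. Twist about $W$, with the base point on the side of $A_0$.
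\end{proof}

Fix $z_0\in\K$ and a large integer $k$, and put $Q=e^{k^2}$. Write $A,B,G_3,\ldots,G_r$ for the image under $\Phi^k$ of the basis in Lemma \ref{lem:topology}, and $\A$ for the set of these elements and their inverses. \emph{All words below are reduced words in $\A$.} The length of a word $w$ is $|w|$, and a conjugacy class is represented by a cyclically reduced word. Since $\Phi^{\pm k}$ sends each original generator to a word of length $O(k)$ in the original generators,
\begin{equation}\label{eq:wordlengths}
|\gamma|\leq Ck\|\gamma\|,\qquad\|\gamma\|\leq Ck|\gamma|.
\end{equation}

The letters $A^{\pm1}$ have \emph{type} $A$, the letters $B^{\pm1}$ have type $B$, and the others are \emph{foreign}. A pair of adjacent letters is a \emph{defect} unless one has type $A$ and the other has type $B$. A word with no foreign letters and no defects is \emph{alternating}. For a conjugacy class $\gamma$, let $\dd(\gamma)$ be its number of defects, read cyclically. For example $\dd(A^p)=|p|$.

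The fixed points of $j_{z_0}(W)$ are distinct from those of $j_{z_0}(A_0)$ and $j_{z_0}(B_0)$. Hence the axes of $j_{z_0}(A)$ and $j_{z_0}(B)$ are at distance
\begin{equation}\label{eq:distance}
h=k\ell_W(z_0)+O(1),
\end{equation}
and their common perpendicular meets the first axis within distance $O(1)$ of $i\in\mathbb H$.

\begin{lem}\label{lem:discs}
After conjugating all $j_z$ by one real matrix of norm $Q^{O(1)}$, there are discs $S_a$, $a\in\A$, with real centers and the following properties. They lie in $|x|\leq Q^C$, and their radii and mutual distances are at least $Q^{-C}$. For $|z-z_0|\leq Q^{-C}$, the map $j_z(a)$ sends the complement of $S_{a^{-1}}$ into $S_a$, at distance at least $Q^{-C}$ from $\partial S_a$.
\end{lem}

\begin{proof}
Straighten the twisted arcs to geodesic arcs orthogonal to the boundary of the convex core of $X_{z_0}$. They have length $O(k)$, and they cut the core into a right-angled polygon of perimeter $O(k)$. A suitable lift $F$ of this polygon has side pairings $j_{z_0}(a)$, $a\in\A$. In the double of the core the arcs become disjoint simple closed geodesics. By the collar lemma, distinct lifts of the arcs are at least $e^{-O(k)}$ apart. The same holds for the complete geodesics containing them, because nearest point projection to the lifted core is $1$-Lipschitz and maps these geodesics to the arcs.

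So the $2r$ half-planes cut off by these geodesics are within distance $O(k)$ of a point of $F$, and are pairwise at least $e^{-O(k)}$ apart. Seen from that point, their intervals at infinity and the gaps between them have size at least $e^{-O(k)}$. Move the point to $i$ and the midpoint of a gap to $\infty$. The polygon $F$ meets the axes of $j_{z_0}(A)$ and $j_{z_0}(B)$, so it lies within $O(k)$ of their common perpendicular. Hence this conjugation has norm $e^{O(k)}$.

The intervals are now the diameters of Schottky discs for $j_{z_0}$. Enlarge each radius by a tenth of the smallest gap. The inclusions then hold with a margin $e^{-O(k)}$. They persist near $z_0$, since the matrices $j_z(a)$ and their derivatives in $z$ have norm $e^{O(k)}$.
\end{proof}

\subsection{Coordinates}

For $|z-z_0|\leq Q^{-C}$ choose a M\"obius coordinate $u$ in which $j_z(A)$ has fixed points $\pm1$ and $j_z(B)$ has fixed points $\pm e^{h}$. After exchanging the names of $B$ and $B^{-1}$ if necessary, the attracting ones are $1$ and $e^h$. At $z_0$ the four fixed points are $Q^{-O(1)}$ apart. So we may take $u$ and $h$ holomorphic in $z$ and real for real $z$, with $u$ given by a matrix of norm $Q^{O(1)}$ and $h(z_0)$ as in \eqref{eq:distance}. For $E\in\{A,B\}$ put
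\[
\kappa_E=\coth\frac{\ell_E}2,\qquad\beta=\kappa_A\kappa_Be^{-h},\qquad\lambda_E=\frac{\beta}{\cosh^2(\ell_E/2)},
\]
and introduce the two coordinates
\[
x_A=\frac u{\kappa_A},\qquad x_B=\frac{e^h}{\kappa_Bu},\qquad\text{so that }x_Ax_B=\frac1\beta.
\]
For $p\neq0$, write $j_z(E^p)$ using $x_E$ on the target and the other coordinate on the source. A direct calculation gives
\begin{equation}\label{eq:normalform}
\varphi_{E^p}(x)=\mu_{E,p}-\frac{\lambda_{E,p}\,x}{1+\mu_{E,p}\beta x},\quad
\mu_{E,p}=\frac{\coth(p\ell_E/2)}{\kappa_E},\quad
\lambda_{E,p}=\lambda_E\frac{\sinh^2(\ell_E/2)}{\sinh^2(p\ell_E/2)}.
\end{equation}
In particular
\begin{equation}\label{eq:goodmaps}
\varphi_{E^{\pm1}}(x)=\pm1-\frac{\lambda_Ex}{1\pm\beta x},\qquad
\varphi_{E^{\pm1}}'(x)=-\frac{\lambda_E}{(1\pm\beta x)^2}.
\end{equation}
Define
\[
\Lambda=-\tfrac12\log\bigl(\lambda_A(z_0)\lambda_B(z_0)\bigr)=k\ell_W(z_0)+O(1),\qquad q=e^{-\Lambda}.
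\]
Then $\Lambda\asymp k$ and $|\beta|\asymp|\lambda_E|\asymp q$. All the maps \eqref{eq:normalform} send $\{|x|\leq2\}$ into itself.

\section{Estimates for derivatives of lengths}\label{sec:deriv}

\begin{prop}\label{prop:direction}
There is $v\in\R^d$ with $|v|\leq Q^{C}$ such that, at $z_0$, we have $\partial_v\lambda_A=\partial_v\lambda_B=0$, $\partial_v\log\beta=1$, and
\[
\partial_v\ell_\gamma\geq c\,\dd(\gamma)-Cq|\gamma|\qquad\text{for all }\gamma\neq1.
\]
\end{prop}

\begin{proof}
We specify tangent vectors by moving the images of $A,B,G_3,\ldots,G_r$ with speed $e^{O(k)}$. The original generators are words of length $O(k)$ in these matrices, whose norms are $e^{O(k)}$. So the resulting vectors in $\R^d$ have norm $Q^{O(1)}$.

\emph{Step 1: words without foreign letters.} Keep the coordinate $u$ and the images of the $G_i$ fixed. Vary $(\ell_A,\ell_B,h)$ so that $\log\beta$ has speed $1$ and $\ell_E$ has speed $\kappa_E$. Then $\lambda_A$ and $\lambda_B$ are stationary, and $h$ has speed $O(1)$. Call this vector $v'$.

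Let $\gamma=E_1^{p_1}\cdots E_l^{p_l}$, where $l$ is even and the $E_i$ alternate between $A$ and $B$. By \eqref{eq:normalform},
\[
\ell_\gamma=\sum_{i=1}^l\bigl(-\log\lambda_{E_i,p_i}+2\log(1+\mu_{E_i,p_i}\beta x_i)\bigr),
\]
where the $x_i$ are the points of a periodic orbit in $|x|\leq2$. Each term $\log(1+\mu_{E_i,p_i}\beta x_i)$ is holomorphic and $O(q)$ when $(\ell_A,\ell_B,h)$ ranges over a complex ball of fixed small radius. So its derivative is $O(q)$. Moreover
\[
-\partial_{v'}\log\lambda_{E,p}=\kappa_E\Bigl(|p|\coth\frac{|p|\ell_E}2-\coth\frac{\ell_E}2\Bigr)\geq c(|p|-1).
\]
Since $\dd(\gamma)=\sum_i(|p_i|-1)$, we obtain
\begin{equation}\label{eq:step1}
\partial_{v'}\ell_\gamma\geq c\,\dd(\gamma)-Cq|\gamma|.
\end{equation}
This also holds for $\gamma=E^p$, where the left side is $|p|\kappa_E$.

\emph{Step 2: the effect of foreign letters.} Suppose $\gamma$ has $f\geq1$ foreign letters. They split it cyclically into at most $f$ non-empty words $w_i$ in $A^{\pm1},B^{\pm1}$. Append at most one letter of type $A$ or $B$ to $w_i$ to obtain a cyclically reduced word $\hat w_i$. Then $\dd(\gamma)\leq\sum\dd(\hat w_i)+2f$ and $\sum|\hat w_i|\leq|\gamma|$.

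The length of a cyclic word is the sum over its letters $a$ of $-\log j_z(a)'(x)$, where $x$ is the limit point coded by the letters following $a$. By Lemma \ref{lem:discs}, each letter contracts the hyperbolic metrics of the discs $S_a$ by a factor $1-Q^{-C}$. So each summand is $O(Q^C)$, and it changes by at most $Q^C(1-Q^{-C})^p$ if the coding of $x$ is altered after its first $p$ letters. Summing these geometric series gives
\[
\ell_\gamma(z)-\sum_i\ell_{\hat w_i}(z)=O(Q^Cf)\qquad\text{for }|z-z_0|\leq Q^{-C}.
\]
Cauchy's estimate and \eqref{eq:step1} now yield
\begin{equation}\label{eq:step2}
\partial_{v'}\ell_\gamma\geq c\,\dd(\gamma)-Cq|\gamma|-Q^Cf.
\end{equation}

\emph{Step 3: a strip deformation.} Let $o_i$ be the center of $S_{G_i}$. Keep the images of $A$ and $B$ fixed, and compose each $j_{z_0}(G_i)$ on the left with $x\mapsto o_i+e^{-y}(x-o_i)$. Let $v''$ be the derivative at $y=0$. Differentiating the trace shows that if a hyperbolic element with attracting and repelling fixed points $x_+,x_-$ is composed with this dilation, then its translation length has derivative
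\[
\frac{x_++x_--2o_i}{x_--x_+}=\frac{(x_--o_i)^2-(x_+-o_i)^2}{(x_--x_+)^2}.
\]
Thus $\partial_{v''}\ell_\gamma$ is a sum of $f$ such terms, one for each occurrence of some $G_i$ in $\gamma$ or in $\gamma^{-1}$. The fixed points are those of the cyclic rotation beginning with that occurrence. So $x_+\in S_{G_i}$, while $x_-$ lies in another disc, and each term is at least $Q^{-C}$.

By \eqref{eq:step2}, the vector $v=v'+Q^{C'}v''$ has the required properties for a large constant $C'$.
\end{proof}

\section{Transfer operators and zeta functions after damping}\label{sec:transfer}

\subsection{Choice of parameters and statement of the main estimate}\label{subsec:parameters}

Fix $0<\epsilon<\frac1{10}$. Let $T$ be large, put $L=\log\log T$, and let $z_0\in\K$. Choose $k$ so that
\[
\Lambda=(1+\epsilon)L+O(1).
\]
Then choose an odd integer $m$ so that
\begin{equation}\label{eq:Tstar}
T_*=\frac{\pi e^{(m-1)\Lambda}}{8\beta(z_0)}\quad\text{satisfies}\quad\tfrac12e^{-2\Lambda}T<T_*\leq\tfrac12T.
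\end{equation}
Put $Y_0=q^{-1}\Lambda^{-4}$, $Y_1=q^{-1}\Lambda^{-2}$ and $N=2^{m+1}\dim V$. We have
\begin{equation}\label{eq:sizes}
m=\frac{\log T}\Lambda+O(1),\quad q^m\asymp\frac1{T_*},\quad Q=e^{O(L^2)},\quad mq\to0,\quad\frac{Y_0}m\to\infty.
\end{equation}
With $v$ as in Proposition \ref{prop:direction}, we call \emph{admissible} the points
\[
z=z_1-\frac{iYv}{T_*},\qquad z_1\in\R^d,\quad|z_1-z_0|\leq T^{-1/2},\quad0\leq Y\leq Y_1.
\]

\begin{lem}\label{lem:damping}
Let $|t-T_*|\leq T_*/2$. For admissible $z$,
\begin{equation}\label{eq:damping}
|e^{-s\ell_\gamma(z)}|\leq\exp\bigl(-\sigma\Re\ell_\gamma(z)-cY\dd(\gamma)+C|\gamma|/\Lambda^2\bigr).
\end{equation}
There is a constant $C_0>0$ such that $Z(s,z)\neq0$ for $\sigma\geq C_0$, if $z$ is admissible or within distance $1/T$ of $\K$.
\end{lem}

\begin{proof}
Taylor's formula, \eqref{eq:wordlengths} and \eqref{eq:sizes} give
\[
\Im\ell_\gamma(z)=-\frac Y{T_*}\partial_v\ell_\gamma(z_0)+O(T^{-4/3}|\gamma|).
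\]
Now \eqref{eq:damping} follows from Proposition \ref{prop:direction}, since $qY\leq\Lambda^{-2}$. For both kinds of $z$ we have $t\Im\ell_\gamma(z)\leq C\|\gamma\|$. The last claim then follows from \eqref{eq:length} and \eqref{eq:selberg}.
\end{proof}

The rest of this section proves the following.

\begin{prop}\label{prop:zeros}
If $z$ is admissible with $Y=Y_0$, then $Z(\cdot,z)$ has at least $cNT_*$ zeros with $\sigma\geq c/\Lambda$ and $|t-T_*|\leq T_*/\Lambda$.
\end{prop}

Fix such a point $z$, and let $s$ range over the rectangle
\[
\mathcal R=\{|\sigma|<10/\Lambda,\ |t-T_*|<2T_*/\Lambda\}.
\]
As in Lemma \ref{lem:damping}, Taylor's formula gives
\begin{equation}\label{eq:args}
\arg\lambda_E=O(T^{-4/3}),\qquad\arg\beta=O(Y_0/T_*).
\end{equation}
Also $\lambda_E$ and $\beta$ differ from their values at $z_0$ by factors $1+O(T^{-1/3})$.

Call a point $x$ \emph{almost real} if $|x|\leq2$ and $\Im x=O(Y_0/T_*)$. For an alternating word $w$, let $\varphi_w$ be the composition of the maps \eqref{eq:goodmaps} for its letters. By \eqref{eq:args} and induction, all the points $\varphi_w(0)$ are almost real, with a uniform constant. If $x$ and $\xi$ are almost real, then
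\begin{equation}\label{eq:modulus}
|(1+\beta\xi x)^{-2s}|=\exp\bigl(O(qY_0)\bigr)=1+O(\Lambda^{-4}).
\end{equation}

\subsection{An induced transfer operator}

Cutting a word at its defects divides it into \emph{pieces}, each of which is an alternating word or a single foreign letter. An \emph{excursion} is a word with at least one defect, whose first and last pieces have length exactly $2m$ and whose other pieces have length less than $4m$. An excursion $w$ has at least $|w|/(8m)$ defects.

Let $w$ be an excursion, or a single letter of type $A$ or $B$. Let $\varphi_w$ be the map $j_z(w)$, written with the coordinate of the type of its first letter on the target, and the coordinate of the type opposite to its last letter on the source. For letters this agrees with \eqref{eq:goodmaps}.

\begin{lem}\label{lem:excursion}
Let $w$ be an excursion with first piece $w_1$. Then $\varphi_w$ maps $\{|x|\leq2\}$ to within $T^{-3/2}$ of the attracting fixed point of $\varphi_{w_1}$. The pole of $\varphi_w$ is $1/(\beta\xi)$, where $\xi$ is almost real and $\frac12\leq|\xi|\leq2$. Apart from almost reality, these statements hold for all complex $z$ with $|z-z_0|\leq T^{-1/3}$.
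\end{lem}

\begin{proof}
For an alternating word $\mathbf a=a_1\cdots a_{2m}$ put $S_{\mathbf a}=j_z(a_1\cdots a_{2m-1})(S_{a_{2m}})$. This disc contains the attracting fixed point of $j_z(\mathbf a)$. By \eqref{eq:goodmaps} and $mq\to0$, the derivative of $j_z(a_1\cdots a_{2m-1})$ at the preimage of that point is $O(Q^Cq^{2m-1})=T^{-2+o(1)}$. The pole of this map lies in $S_{a_{2m-1}^{-1}}$, so its distortion on $S_{a_{2m}}$ is $O(Q^C)$. Hence $S_{\mathbf a}$ has diameter at most $T^{-3/2}$ in the coordinate of the type of $a_1$. In that coordinate the fixed point is $\pm1+O(q)$, and it is a limit of points $\varphi_{\mathbf a\cdots\mathbf a}(0)$.

Let $w_2$ be the last piece of $w$. By Lemma \ref{lem:discs}, $j_z(w)$ maps the complement of $S_{w_2^{-1}}$ into $S_{w_1}$. In particular the pole of $\varphi_w$ lies in $S_{w_2^{-1}}$. The source coordinate of $\varphi_w$ has the type opposite to the first letter of $w_2^{-1}$. Since $x_Ax_B=1/\beta$, the disc $S_{w_2^{-1}}$ is disjoint from $\{|x|\leq2\}$ in this coordinate, and its points have the stated form.
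\end{proof}

We can therefore define $\tau_w=-\log(\pm\varphi_w')$ as a holomorphic function on $|x|<2$, $|z-z_0|<T^{-1/3}$ that is real when $x$ and $z$ are real.

We now build a graph as in \S\ref{subsec:operators}. Its vertices are the $2^{m+1}$ alternating words $\mathbf c$ of length $m$. The disc $D_{\mathbf c}$ has center $x_{\mathbf c}=\varphi_{\mathbf c}(0)$ and radius
\[
R=\Lambda q^m\asymp\Lambda/T_*,
\]
so all its points are almost real. Let $w$ be an excursion or a letter of type $A$ or $B$, whose last letter has type different from the first letter of $\mathbf c$. There is then an edge labeled $w$ from $\mathbf c$ to the word $\mathbf c'$ formed by the first $m$ letters of $w\mathbf c$. It carries $w$, $\varphi_w$ and $\tau_w$. The set $\varphi_{\mathbf c'}(\{|x|\leq2\})$ has diameter $O(q^m)$. So \eqref{eq:goodmaps} and Lemma \ref{lem:excursion} give, for every edge,
\begin{equation}\label{eq:inclusion}
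|\varphi_w(x)-x_{\mathbf c'}|\leq CR/\Lambda\qquad(x\in D_{\mathbf c}).
\end{equation}
Let $\LL_s$ be the transfer operator of this graph.

\begin{lem}\label{lem:small}
For each vertex $\mathbf c$, the sum of $\sup_{s\in\mathcal R}\sup_{D_{\mathbf c}}|e^{-s\tau_w}|$ over the excursions $w$ labeling edges from $\mathbf c$ is at most $4^{-m}$.
\end{lem}

\begin{proof}
If the first and last letters of $w$ have different types, put $\hat w=w$. Otherwise put $\hat w=aw$, with $a$ a letter of the other type. Then $\hat w$ is cyclically reduced and $\dd(\hat w)\geq|w|/(8m)$. Let $x'$ be the attracting fixed point of $\varphi_w$ or $\varphi_a\circ\varphi_w$, respectively. It is almost real by Lemma \ref{lem:excursion}. We have $\ell_{\hat w}(z)=\tau_w(x')$ in the first case and $\ell_{\hat w}(z)=\tau_w(x')+\tau_a(\varphi_w(x'))$ in the second. These identities hold for real $z$, and hence for our $z$ by analytic continuation.

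By \eqref{eq:args} and \eqref{eq:modulus}, $|e^{-s\tau_a}|\asymp1$ at almost real points. By Lemma \ref{lem:excursion}, $\tau_w(x)-2\log(1-\beta\xi x)$ is constant in $x$. So \eqref{eq:modulus} gives $\sup_{D_{\mathbf c}}|e^{-s\tau_w}|\leq C|e^{-s\ell_{\hat w}(z)}|$. On $\mathcal R$ we have $|\sigma|\Re\ell_{\hat w}(z)\leq C|w|$, by \eqref{eq:length} and \eqref{eq:wordlengths}. Since $Y_0/m\to\infty$, Lemma \ref{lem:damping} yields
\[
\sup_{D_{\mathbf c}}|e^{-s\tau_w}|\leq\exp(-cY_0|w|/m).
\]
There are at most $(2r)^l$ words of length $l$, and $|w|\geq4m$. The sum is thus at most $e^{-cY_0}\leq4^{-m}$.
\end{proof}

\begin{lem}\label{lem:factor}
The functions $Z(s,z)$ and $\det(1-\LL_s)$ have the same zeros in $\mathcal R$, with multiplicity.
\end{lem}

\begin{proof}
Call a conjugacy class \emph{visible} if, read cyclically, it has no defects or has a piece of length at least $4m$. The labels along a closed path concatenate to a visible class. Conversely, a visible class has exactly one decomposition into labels. If it has no defects, the labels are its letters. Otherwise, in each piece of length at least $4m$, the first $2m$ letters end an excursion, the last $2m$ letters begin an excursion, and the letters in between are single labels. The labels determine the vertices. So primitive closed paths correspond bijectively to visible classes that are not proper powers, and $\ell_p=\ell_{\gamma_p}(z)$ by analytic continuation from real $z$.

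A class that is not visible has $\dd(\gamma)\geq|\gamma|/(4m)$. As in Lemma \ref{lem:small}, the sum of $|e^{-s\ell_\gamma(z)}|$ over these classes converges uniformly on $\mathcal R$ and is $o(1)$. Their factors in \eqref{eq:selberg} therefore multiply to a holomorphic function $Z_1$ without zeros in $\mathcal R$.

For $\sigma>3/\Lambda$, the suprema of the weights of the edges leaving any vertex have sum at most $2e^{-3}+o(1)<1$, by \eqref{eq:args}, \eqref{eq:modulus} and Lemma \ref{lem:small}. So the sum over visible classes converges too. Then \eqref{eq:euler} and \eqref{eq:selberg} give $Z(s,z)=Z_1(s)\det(1-\LL_s)$ on this part of $\mathcal R$, and hence on all of it.
\end{proof}

\subsection{The operator is almost a multiple of a unitary matrix}

Let $\mathcal C$ be the $N$-dimensional space of $V$-valued functions that are constant on each $D_{\mathbf c}$.

\begin{lem}\label{lem:unitary}
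Uniformly for $s\in\mathcal R$ we can write
\[
\LL_s=\sqrt2\,e^{-\sigma\Lambda}(\U+\mathcal E),\qquad\|\mathcal E\|=o(1),\quad\|\mathcal E\|_1=o(N),
\]
where $\|\cdot\|_1$ is the trace norm. The operator $\U=\U(s)$ is unitary on $\mathcal C$, vanishes on $\mathcal C^\perp$, and satisfies $|\operatorname{Tr}\U^l|\leq\min(N,2^{l+1}\dim V)$ for $l\geq1$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:small} and \eqref{eq:inclusion}, the excursions contribute $O(2^{-m})$ in operator norm and $O(2^{-m}\dim V)$ in trace norm.

An edge from $\mathbf c$ labeled $E^{\pm1}$ has weight $\lambda_E^s(1\pm\beta x)^{-2s}$. Write its value at $x_{\mathbf c}$ as $e^{-\sigma\Lambda}\omega_\pm(\mathbf c)$. By \eqref{eq:args} and \eqref{eq:modulus}, $|\omega_\pm(\mathbf c)|=1+O(1/\Lambda)$. Over $D_{\mathbf c}$ the weight varies by a factor $1+O(T_*qR)=1+O(q\Lambda)$. By \eqref{eq:inclusion}, composing the $\nu$th basis vector of $H^2(D_{\mathbf c'})$ with $\varphi_{E^{\pm1}}$ gives a function bounded by $(C/\Lambda)^\nu$. So the operator of this edge is
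\[
f\longmapsto e^{-\sigma\Lambda}\omega_\pm(\mathbf c)\rho(E)^{\mp1}f(x_{\mathbf c'}),
\]
up to an error of norm $O(1/\Lambda)$ and trace norm $O(\dim V/\Lambda)$. Two such edges enter each vertex and two leave it. The total error therefore has norm $O(1/\Lambda)$ and trace norm $O(N/\Lambda)$.

Fix an alternating word $\mathbf b$ of length $m-1$. Let $\mathbf c_\pm$ be its two alternating extensions on the right, and $E^{\pm1}\mathbf b$ its two alternating extensions on the left. Each $\mathbf c_\pm$ has one single-letter edge to each $E^{\pm1}\mathbf b$. As $\mathbf b$ varies, the pairs $\{\mathbf c_\pm\}$ partition the vertices, and so do the pairs $\{E^{\pm1}\mathbf b\}$. Up to a permutation and the factor $e^{-\sigma\Lambda}$, the main term is thus the direct sum of the blocks
\begin{equation}\label{eq:block}
\begin{pmatrix}\omega_+(\mathbf c_+)&\omega_-(\mathbf c_+)\\ \omega_+(\mathbf c_-)&\omega_-(\mathbf c_-)\end{pmatrix}
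\begin{pmatrix}\rho(E)^{-1}&0\\0&\rho(E)\end{pmatrix}.
\end{equation}
Since $m-1$ is even and $mq\to0$, formula \eqref{eq:goodmaps} gives
\[
x_{\mathbf c_+}-x_{\mathbf c_-}=\varphi_{\mathbf b}(1)-\varphi_{\mathbf b}(-1)=2e^{-(m-1)\Lambda}(1+o(1)),
\]
uniformly in $\mathbf b$. By \eqref{eq:Tstar},
\[
\frac{\omega_+(\mathbf c_+)\,\omega_-(\mathbf c_-)}{\omega_-(\mathbf c_+)\,\omega_+(\mathbf c_-)}
=\exp\bigl(-4s\beta(x_{\mathbf c_+}-x_{\mathbf c_-})(1+o(1))\bigr)=e^{-i\pi+o(1)}.
\]
A $2\times2$ matrix with entries of modulus $1$ for which this ratio is $-1$ has orthogonal rows. So each block \eqref{eq:block} is $\sqrt2$ times a unitary, up to an error of norm $o(1)$. These unitaries define $\U$. The non-zero $\mathrm{End}(V)$-valued entries of $\U$ have norm at most $1$ and occur only along single-letter edges. There are at most $2^{l+1}$ closed paths of length $l$ along such edges, which gives the bound on the trace.
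\end{proof}

\subsection{Proof of Proposition \ref{prop:zeros}}

Write $\zeta(s)=\det(1-\LL_s)$ and $\alpha=\sqrt2e^{-\sigma\Lambda}$. Let $\sigma_-$ be the value of $\sigma$ where $\alpha=6/5$, so that $\sigma_-=\Lambda^{-1}\log(5\sqrt2/6)>0$. Let $\sigma_+=3/\Lambda$, where $\alpha<1/10$.

On both lines $\sigma=\sigma_\pm$ we have $\|(1-\alpha\U)^{-1}\|\leq5$. So Lemma \ref{lem:unitary} gives $\log|\zeta|=\log|\det(1-\alpha\U)|+o(N)$ there. For $|a|\leq5/6$,
\[
\bigl|\log|\det(1-a\U)|\bigr|\leq\sum_{l\geq1}(5/6)^l\min(N,2^{l+1}\dim V)=o(N).
\]
Unitarity gives $|\det(1-\alpha\U)|=\alpha^N|\det(1-\alpha^{-1}\U)|$. Therefore
\begin{equation}\label{eq:twolines}
\log|\zeta(\sigma_-+it)|=N\log\tfrac65+o(N),\qquad\log|\zeta(\sigma_++it)|=o(N).
\end{equation}

Choose $t_1,t_2$ just inside the ends of $[T_*-T_*/\Lambda,T_*+T_*/\Lambda]$ that are not ordinates of zeros. Littlewood's lemma \cite[\S9.9]{Ti} states that the sum over the zeros $s_0$ in $[\sigma_-,\sigma_+]\times[t_1,t_2]$ satisfies
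\[
2\pi\sum(\Re s_0-\sigma_-)=\int_{t_1}^{t_2}\log\Bigl|\frac{\zeta(\sigma_-+it)}{\zeta(\sigma_++it)}\Bigr|\,dt+\int_{\sigma_-}^{\sigma_+}\bigl(\arg\zeta(\sigma+it_2)-\arg\zeta(\sigma+it_1)\bigr)d\sigma.
\]
On the line $\sigma=\sigma_+$ we have $\|\LL_s\|\leq\frac12$, so the trace series defines a continuous logarithm of $\zeta$ of size $O(N)$. On all of $\mathcal R$ we have $\log|\zeta|\leq\|\LL_s\|_1\leq CN$. Jensen's formula on the discs of radius $6/\Lambda$ about $\sigma_++it_1$ and $\sigma_++it_2$ then shows that $\arg\zeta=O(N)$ on the horizontal sides \cite[\S9.4]{Ti}. By \eqref{eq:twolines},
\[
\sum(\Re s_0-\sigma_-)\geq cNT_*/\Lambda.
\]
Each term is at most $3/\Lambda$, and Lemma \ref{lem:factor} finishes the proof. \qed

\section{The average of the rightmost zeros over real surfaces}\label{sec:average}

\subsection{Statement of the main probabilistic estimate}

We write $|\cdot|$ for Lebesgue measure on $\R^d$.

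\begin{prop}\label{prop:cubes}
Let $T$ be large and let $H$ be an integer with $\exp(L^3)\leq H\leq\exp(L^4)$. Divide a cube $I\subset\K$ of side $H/T$ into cubes $I'$ of side $1/(HT)$. Then a proportion at least $c/L$ of these satisfy
\[
\bigl|\{z\in I':\ \mathcal N_{X_z,\rho}(T)<(\dim V)F_{2\epsilon}(T)\}\bigr|\leq(\log T)^{-3}|I'|.
\]
\end{prop}

We take $z_0$ to be the center of $I$ and use the notation of \S\ref{subsec:parameters}.

\subsection{A bounded subharmonic function}

Let $M=\lceil NT_*/\Lambda\rceil$, and put
\[
\Omega=\{-1\leq\sigma\leq C_0,\ |t-T_*|\leq T_*/2\},\qquad
\psi(s)=\sigma+(4C_0+8)\frac{\sigma^2-(t-T_*)^2}{T_*^2}.
\]
The function $\psi$ is harmonic and at most $C_0+1$ on $\Omega$. It is negative on the left, top and bottom sides, and it is positive in $\Omega$ only where $\sigma>0$. Define
\[
U(z)=\frac1M\max_{\mathcal S}\sum_{s\in\mathcal S}\psi(s),
\]
where $\mathcal S$ runs over the collections of at most $M$ zeros of $Z(\cdot,z)$ in $\Omega$. Zeros may be repeated according to multiplicity, and $\mathcal S$ may be empty. Thus $0\leq U\leq C_0+1$, however many zeros there are.

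\begin{lem}\label{lem:subharmonic}
On the set of points $z$ that are admissible or within $1/T$ of $\K$, the function $U$ is continuous. It is subharmonic on every open subset of a complex line that lies in this set.
\end{lem}

\begin{proof}
By Lemma \ref{lem:damping} there are no zeros on the right side of $\Omega$. Near a given parameter, move the other three sides slightly inward so that they contain no zeros either. This does not change $U$, since $\psi<0$ near those sides. The zeros inside are now the roots of a monic polynomial with holomorphic coefficients, which proves continuity. On a complex line, away from a discrete set, the roots are locally holomorphic functions. There $U$ is a maximum of finitely many harmonic functions. The discrete set is removable by continuity.
\end{proof}

\begin{lem}\label{lem:mean}
We have $\int_IU(z)\,dz\geq c|I|/L$.
\end{lem}

\begin{proof}
Let $I_0$ be the cube with the same center as $I$ and half the side. For $z_1\in I_0$, consider $U(z_1-yv/T_*)$ on the half-disc $|y|\leq Y_1$, $\Im y\geq0$. Since $Y_1|v|/T_*\leq e^{O(L^2)}/T$, all these parameters are admissible, and those with $y$ real lie in $I$.

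At $y=iY_0$, Proposition \ref{prop:zeros} supplies at least $M$ zeros with $\psi\geq c/\Lambda-C/\Lambda^2$. So $U\geq c/\Lambda$ at this point. Seen from $iY_0$, the circular part of the boundary has harmonic measure $O(Y_0/Y_1)=O(\Lambda^{-2})$. Let $\omega$ be the harmonic measure restricted to the diameter. Lemma \ref{lem:subharmonic} gives
\[
\int_{-Y_1}^{Y_1}U(z_1-yv/T_*)\,d\omega(y)\geq c/\Lambda-C/\Lambda^2.
\]
Integrating over $z_1\in I_0$ and using $U\geq0$ proves the lemma.
\end{proof}

\subsection{Regularity at small scales}

The next lemma is a simple inequality of Remez type; compare \cite{Br}.

\begin{lem}\label{lem:remez}
Let $f$ be continuous on the closed unit ball of $\C^d$ and subharmonic on complex lines in its interior, with $0\leq f\leq1$. Let $J$ be a real cube of diameter $a\leq\frac12$ containing $0$. If $S\subset J$ is compact and $|S|\geq\eta|J|$, then
\[
f(0)\leq\sup_Sf+C\frac{\log(2/\eta)}{\log(1/a)}.
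\]
\end{lem}

\begin{proof}
We may assume $0\notin S$. By polar coordinates, some ray from $0$ meets $S$ in a set $S'\subset[0,a]$ of length at least $c\eta a$. Restrict $f$ to the complex line containing this ray. The logarithmic capacity of $S'$ satisfies $c\eta a\leq\operatorname{cap}S'\leq a/4$. If $\mu$ is the equilibrium measure, then
\[
g(y)=\int\log|y-x|\,d\mu(x)-\log\operatorname{cap}S'
\]
is positive and harmonic off $S'$; see \cite{Ra}. We have $g(0)\leq\log(C/\eta)$, and $g\geq\log(1/a)$ on $|y|=1$. The maximum principle gives $f\leq\sup_Sf+g/\log(1/a)$ on the unit disc minus $S'$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:cubes}}

Since $U$ is bounded, Lemma \ref{lem:mean} gives a constant $c_1>0$ such that a proportion at least $c/L$ of the cubes $I'$ contain a point $z'$ with $U(z')\geq2c_1/L$. Fix such a cube. Suppose that $\{z\in I':U(z)\leq c_1/L\}$ has relative measure at least $\eta=(\log T)^{-3}$. Apply Lemma \ref{lem:remez} to $U/(C_0+1)$ on the ball of radius $1/T$ about $z'$. It gives
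\[
U(z')\leq\frac{c_1}L+\frac{CL}{\log H}\leq\frac{c_1}L+\frac C{L^2},
\]
which is a contradiction for large $T$.

So $U>c_1/L$ outside a subset of $I'$ of relative measure at most $\eta$. At any point where this holds, at least $cM/L$ zeros in $\Omega$ have $\psi>0$. They satisfy $\sigma>0$ and $1\leq t\leq T$. By \eqref{eq:Tstar} and \eqref{eq:sizes},
\[
\frac{cM}L\geq(\dim V)\,Te^{-O(L)}\,2^{\log T/((1+\epsilon)L+O(1))}\geq(\dim V)F_{2\epsilon}(T).
\]
This proves the proposition. \qed

\section{Proof of Theorems \ref{thm:main}, \ref{thm:covers} and \ref{thm:twisted}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:twisted}]
Let $T$ be large, and put
\[
H=\lceil\exp(L^3)\rceil,\qquad J=\lceil L^3\rceil,\qquad T^{(l)}=TH^{-2l}\quad(0\leq l\leq J).
\]
Then $T^{(l)}\geq Te^{-O(L^6)}$. So Proposition \ref{prop:cubes} applies at each height $T^{(l)}$ with this same $H$, and $F_{2\epsilon}(T^{(l)})\geq F_{3\epsilon}(T)$. The small cubes at height $T^{(l)}$ have side $1/(HT^{(l)})=H/T^{(l-1)}$. They are therefore the large cubes at height $T^{(l-1)}$.

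Tile $\K$ by cubes of side $H/T^{(J)}$, leaving out a set of measure $T^{-1+o(1)}$. Apply Proposition \ref{prop:cubes} at height $T^{(J)}$ to each tile, and set aside the small cubes that satisfy its conclusion. Apply it at height $T^{(J-1)}$ to each remaining cube, and continue up to height $T$. The points that are never set aside have measure at most $(1-c/L)^J|\K|=O(e^{-cL^2})$.

The cubes that are set aside have disjoint interiors. On each of them, outside a subset of relative measure $O((\log T)^{-3})$, we have for some $l$
\[
\mathcal N_{X_z,\rho}(T)\geq\mathcal N_{X_z,\rho}(T^{(l)})\geq(\dim V)F_{3\epsilon}(T).
\]
The exceptional subset of $\K$ thus has measure $O((\log T)^{-3})$, uniformly in $\rho$. The map $z\mapsto X_z$ is a submersion, and $\mathcal K$ is covered by the images of the interiors of finitely many such cubes $\K$. So the exceptional subset of $\mathcal K$ also has measure $O((\log T)^{-3})$. Replacing $\epsilon$ by $\epsilon/3$ completes the proof.
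\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:covers}]
Fix $\rho$ and a small rational $\epsilon>0$. Apply Theorem \ref{thm:twisted} with $\epsilon/2$ at the heights $2^l$. By the Borel--Cantelli lemma, almost every $X$ satisfies $\mathcal N_{X,\rho}(2^l)\geq(\dim V)F_{\epsilon/2}(2^l)$ for all large $l$. Since $\mathcal N_{X,\rho}$ is non-decreasing, $\mathcal N_{X,\rho}(T)\geq(\dim V)F_\epsilon(T)$ for all large $T$.

The surface $\Sigma$ has only countably many finite covers. So one set of full measure works for every $\epsilon$, for the trivial representation, and for every $\rho_n^0$. By \S\ref{subsec:zeta}, the zeros counted are resonances of $X$ in the first case and new resonances of $X_n$ in the second.
\end{proof}

\end{document}
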